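\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\cost}{cost}
\DeclareMathOperator{\ic}{ic}
\DeclareMathOperator{\ov}{over}
\DeclareMathOperator{\lst}{list}

\title{A Quasi-Polynomial Approximation Scheme for\\ Interval Completion in Minor-Free Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\textsc{Interval Completion} asks for the fewest edges whose addition turns a graph into an interval graph. If the original edges are counted too, it becomes the problem of minimizing the profile of a sparse symmetric matrix. On planar graphs, the best known approximation ratio for the profile is the $O(\log\log n)$ of Rao and Richa. For the number of added edges, to our knowledge, not even a polylogarithmic ratio was known.

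We give a deterministic quasi-polynomial time $(1+\eps)$-approximation for the number of added edges, and hence for the profile, on every graph class that excludes a minor. The proof has two main ingredients. The first is a separator theorem in which all separator vertices are routed to a bounded number of portals with arbitrarily small average vertex congestion. The second shows that, in a nearly optimal ordering, every part of a shallow decomposition occupies only polylogarithmically many intervals.
\end{abstract}

\section{Introduction}

Envelope methods store each row of a sparse symmetric matrix from its first nonzero entry up to the diagonal. The space this takes is the \emph{profile} of the matrix, and it depends on the order of the rows and columns. The minimum profile equals the least number of edges in an interval graph that contains the graph $G$ of the matrix~\cite{Bil}. Thus it equals $|E(G)|+\ic(G)$, where $\ic(G)$ is the least number of edges whose addition makes $G$ an interval graph. Computing this number is the classical NP-hard problem \textsc{Interval Completion}~\cite[GT35]{GJ}.

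The two objectives have the same optimal solutions, but $\ic(G)$ is the more demanding one to approximate, because it can be much smaller than $|E(G)|$. The known polylogarithmic guarantees concern the profile. For planar graphs, Rao and Richa~\cite{RR} obtained the ratio $O(\log\log n)$ in 1998. We know of no improvement since then, even in quasi-polynomial time, and of no polylogarithmic ratio for $\ic(G)$ on planar graphs.

Many other problems have approximation schemes on planar graphs. The usual techniques behind them sacrifice a small part of the graph and solve the rest by dynamic programming. This is difficult for orderings, where a single neglected edge may be stretched across the whole ordering. In this work, we show that approximation schemes for both objectives nevertheless exist.

\subsection{Overview of Our Contribution}

\begin{theorem}[Simplified Main Result]
For every fixed $h$ and $\eps>0$, both $\ic(G)$ and the minimum profile can be approximated within a factor of $1+\eps$ on $n$-vertex $K_h$-minor-free graphs, deterministically and in time $n^{O(\log^6n)}$.
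\end{theorem}

No bound on the degrees is needed, and the exponent is polynomial in $h$ and $1/\eps$. The full statement is Theorem~\ref{thm:main}. Apart from the edge bound for minor-free graphs, its proof is self-contained.

\paragraph{Limitations.}
The running time is not polynomial, and we leave the existence of a polynomial-time scheme open. We also do not determine the complexity of the exact problem on planar graphs.

\subsection{Proof Techniques and Technical Challenges}

\paragraph{Basic Idea.}
We cut the graph along a balanced vertex separator and give each side its own copy of every separator vertex. Both copies are tied to one of a few \emph{portals} by \emph{wires}, whose lengths are added to the objective. The two sides now share only the portals. Any ordering of the new instance yields an ordering of the old one at no greater cost, since the wires pay for merging the copies.

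\paragraph{Keeping the Wires Short.}
The wires must be short in an optimal ordering, which we do not know. We therefore compute a list of separators such that, for \emph{every} assignment of lengths to vertices, some member can be joined to its portals by paths of small total length.

\paragraph{Counting Only Added Edges.}
An error proportional to the profile would be too large. We show that the places where an ordering is wider than a constant account for only $O_h(1)$ times the number of added edges. By guessing a few vertices at each step, we confine all copies and wires to these places.

\paragraph{Limiting the Interleaving.}
The two sides of a separator still compete for positions, and they may alternate very often. An exchange argument shows that the width of one side, measured where it is interrupted, first falls and then rises. So this width passes through few powers of $1+\delta$, and between such changes we can place one side entirely before the other.

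\paragraph{Article Structure.}
Section~\ref{sec:prelim} sets up notation. Section~\ref{sec:results} states the results, and Section~\ref{sec:impl} lists consequences. Sections~\ref{sec:sep}--\ref{sec:final} contain the proofs.

\subsection{Related Work}

On general graphs, the profile can be approximated within $O(\log n)$~\cite{RR} and $O(\sqrt{\log n}\log\log n)$~\cite{CHKR,FL}. A constant ratio is ruled out under the Small Set Expansion Hypothesis~\cite{WAPL}. The number $k=\ic(G)$ has mostly been studied as a parameter. It can be computed in time $k^{O(\sqrt k)}n^{O(1)}$~\cite{BFPP}, and the problem has a polynomial kernel~\cite{SBX}.

Portals go back to Arora~\cite{Aro}. Balanced cuts with few centers underlie the low-treewidth embeddings of minor-free metrics by Cohen-Addad, Le, Pilipczuk and Pilipczuk~\cite{CLPP}. The closest result to our separator theorem is the recent balanced cut of Le~\cite{Le}. His construction also chooses radii by volume, selects few centers, normalizes distances by the distance to these centers, and ends with a minimax argument. We claim no novelty for that outline. Le's cuts pay for each rerouted edge, and his extension to minor-free graphs uses the Robertson--Seymour decomposition. We need to pay once per separator vertex, whatever its degree. We obtain this, with polynomial dependence on $h$, by adapting the separator proof of Alon, Seymour and Thomas~\cite{AST}. Passing from lengths to congestion by multiplicative weights follows R\"acke~\cite{Rac}.

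Rounding counts to powers of $1+\delta$ along a decomposition was used by Lampis~\cite{Lam} and, on decompositions of logarithmic depth, by Dreier, Ganian and Hamm~\cite{DGH}. Our bound on the interleaving is an approximate, min-sum analogue of the Dealternation Lemma of Boja\'nczyk and Pilipczuk~\cite{BP}. The exchange step in its proof is Smith's ratio rule~\cite{Smi}.

\section{Preliminaries}\label{sec:prelim}

Let $[j]=\{1,\dots,j\}$. For a numerical function $y$ on vertices, $y(S)$ is its sum over a set or subgraph $S$. Sums over walks count repetitions. Open and closed neighborhoods are written $N(\cdot)$ and $N[\cdot]$.

\subsection{Minors}

Fix $h\ge3$. By the theorem of Kostochka and Thomason~\cite{Kos,Tho}, there is an explicit integer $d=O(h\sqrt{\log h})$ such that every $K_h$-minor-free graph with $j$ vertices has at most $dj$ edges. We take $d\ge h$.

\subsection{Orderings and Wires}

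A \emph{wired graph} is a graph together with a multiset of pairs of distinct vertices, called \emph{wires}. Wires are ignored when we speak of neighbors, components or minors. An ordinary graph has no wires.

An \emph{ordering} of a wired graph with $\nu$ vertices is a bijection $\pi$ from its vertices to $[\nu]$. The \emph{gap} $g\in\{0,\dots,\nu\}$ lies between positions $g$ and $g+1$. Let $f(v)$ be the leftmost vertex of $N[v]$. If $f(v)\ne v$, the pair $\{f(v),v\}$ is the \emph{link of $v$}. Every wire also counts as a link. The \emph{length} of a link is the difference between the positions of its ends.

The \emph{front} $\Phi(g)$ is the set of vertices whose link crosses $g$. These are the vertices to the right of $g$ that have a neighbor to its left. The \emph{load} $\lambda_\pi(g)$ is the number of links that cross $g$, including wires. We define
\[
\cost(\pi)=\sum_g\lambda_\pi(g),
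\]
which is the total length of the links. For an ordinary graph, this is the profile of $\pi$. We recall the standard connection to interval graphs.

\begin{lemma}\label{lem:profile}
Every ordering $\pi$ of a graph $G$ defines an interval supergraph $G_\pi$ with $\cost(\pi)$ edges, in which every front is a clique. Moreover, $\min_\pi\cost(\pi)=|E(G)|+\ic(G)$.
\end{lemma}
\begin{proof}
Give $v$ the interval $[\pi(f(v)),\pi(v)]$. If $\pi(u)<\pi(v)$, the two intervals meet exactly when $v\in\Phi(\pi(u))$. All intervals of $\Phi(g)$ contain $g$. This proves the first statement.

Conversely, take any interval supergraph and let $\pi$ sort its intervals by right endpoint. If $v\in\Phi(\pi(u))$, then the interval of $v$ ends no earlier than that of $u$, and it meets an interval that ends no later. So $u$ and $v$ are adjacent, and the supergraph contains $G_\pi$.
\end{proof}

\subsection{Calm and Busy Gaps}

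A gap is \emph{calm} if its load is at most $4d$, and \emph{busy} otherwise. The gaps $0$ and $\nu$ are calm. Let $\Lambda(\pi)$ be the total load of the busy gaps.

\begin{lemma}\label{lem:busy}
Every ordering $\pi$ of a $K_h$-minor-free graph $G$ satisfies
\[
\Lambda(\pi)\le6d\,(\cost(\pi)-|E(G)|).
\]
\end{lemma}
\begin{proof}
Suppose that $G_\pi$ has $j$ added edges, and let $U$ be the set of their endpoints. Let $D$ be the set of vertices $u$ for which the gap $\pi(u)$ is busy. Then $|U|\le2j$ and $|D|\le\Lambda(\pi)/(4d)$.

The vertices of a front outside $U$ form a clique in $G$, so there are fewer than $h$ of them. Hence $G_\pi[D\cup U]$ has at least $\Lambda(\pi)-h|D|$ edges. It has at most $j+d(|D|+2j)$ edges. Therefore
\[
\Lambda(\pi)\le(2d+1)j+2d|D|\le3dj+\Lambda(\pi)/2.\qedhere
\]
\end{proof}

\section{Our Main Theorems}\label{sec:results}

\begin{theorem}[Approximation of Interval Completion]\label{thm:main}
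Given $h$, a rational $0<\eps\le1$ and a $K_h$-minor-free graph $G$ with $n\ge2$ vertices, we can compute an interval supergraph of $G$ with at most $(1+\eps)\ic(G)$ added edges. The algorithm is deterministic, uses polynomial space, and runs in time
\[
n^{O(h^8\eps^{-3}\log^6n)}.
\]
\end{theorem}

The algorithm uses separators of the following kind.

\begin{definition}[Portal Separator]
A \emph{portal separator} of a graph $K$ consists of disjoint vertex sets $P$ and $X$ and, for each $x\in X$, a path $Q_x$ in $K$ from $x$ to a vertex of $P$. Every component of $K-P-X$ must have at most $2|V(K)|/3$ vertices. The last vertex of $Q_x$ is the \emph{portal} of $x$.
\end{definition}

\begin{theorem}[Portal Separators]\label{thm:sep}
Let $K$ be a connected $K_h$-minor-free graph with vertex set $V$, and let $0<\eta\le1$ be rational. In time polynomial in the input size, $h$ and $1/\eta$, we can compute a list of portal separators with the following properties.
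\begin{itemize}
\item Every member has $|P|=O(dh^3/\eta^2)$ and $|X|\le\eta|V|$.
\item For every $y\colon V\to\mathbb R_{\ge0}$, some member satisfies $\sum_{x\in X}y(Q_x)\le\eta\,y(V)$.
\end{itemize}
\end{theorem}

\section{Implications}\label{sec:impl}

\paragraph{Matrix Profile.}
We have $|E(G)|+(1+\eps)\ic(G)\le(1+\eps)(|E(G)|+\ic(G))$. Lemma~\ref{lem:profile} therefore gives the following.

\begin{corollary}
Within the bounds of Theorem~\ref{thm:main}, we can compute an ordering whose profile is at most $1+\eps$ times the minimum.
\end{corollary}

\paragraph{Hardness of Approximation.}
For fixed $h$ and $\eps>0$, approximating either objective within $1+\eps$ on $K_h$-minor-free graphs is not NP-hard, unless all of NP can be solved in quasi-polynomial time.

\paragraph{Growing Parameters.}
The running time remains quasi-polynomial when $h$ and $1/\eps$ are polylogarithmic in $n$. For example, we obtain the ratio $1+1/\log n$ on graphs of polylogarithmic genus.

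\part*{Proofs}

\section{Portal Separators}\label{sec:sep}

Let $K$ and $V$ be as in Theorem~\ref{thm:sep}. Until Section~\ref{sec:mw}, we fix positive rational vertex lengths $\ell$ with $\ell(V)=1$. Give each edge $uv$ the length $(\ell(u)+\ell(v))/2$, and let $\rho$ be the resulting metric. Its closed balls $B(v,s)$ are connected.

All constructions in this section take polynomial time. Where a set is defined by a random threshold, there are polynomially many outcomes, and we take the best one.

\subsection{Choosing the Portals}

\begin{lemma}\label{lem:net}
For $0<\gamma<1$, we can find a nonempty set $P$ with $|P|\le2\lceil8d/\gamma\rceil$ such that, writing $r(v)=\rho(v,P)$,
\[
\ell\bigl(N[B(v,r(v)/3)]\setminus P\bigr)\le\gamma\qquad\text{for all }v\notin P.
\]
\end{lemma}
\begin{proof}
Let $M=\lceil8d/\gamma\rceil$ and $P_0=\{v:\ell(v)>1/M\}$, so that $|P_0|<M$. Call a ball $B$ \emph{heavy} if $\ell(N[B]\setminus P_0)>\gamma$. For each $v$ that is the center of a heavy ball, let $s(v)$ be the least radius of such a ball. Scan the balls $B(v,s(v))$ by increasing radius, and select each one that is disjoint from those selected before.

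Let $P$ consist of $P_0$, the selected centers and one arbitrary vertex. If $v\notin P$ and $s(v)$ is defined, then $B(v,s(v))$ meets a selected ball of no greater radius. Thus $0<r(v)\le2s(v)$. It follows that $B(v,r(v)/3)$ is not heavy for any $v\notin P$.

It remains to show that fewer than $M$ balls are selected. Suppose that $B_1,\dots,B_M$ are disjoint and heavy. Independently, keep each $B_i$ with probability $1/2$ and mark each $v\notin P_0$ with probability $M\ell(v)$. Form a minor of $K$ by contracting the kept balls and deleting the unmarked vertices outside them. Its expected number of vertices is at most $3M/2$.

A vertex $v\in N(B_i)\setminus P_0$ lies in at most one other ball. So it appears in the minor as a separate vertex adjacent to $B_i$ with probability at least $M\ell(v)/4$. Since $\sum_i\ell(B_i)\le1$, the expected number of edges is at least
\[
\frac M4\,(M\gamma-1)>d\cdot\frac{3M}2 .
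\]
This contradicts the definition of $d$.
\end{proof}

Fix this $P$, and let $K'=K-P$. We regard $r(x)$ as the price of putting $x$ into the separator.

\subsection{Fencing Off Walks}

\begin{lemma}\label{lem:fence}
For every $v\notin P$, we can find a set $Y_v\subseteq V(K')$ with $r(Y_v)\le9\gamma$ such that every component $C$ of $K'-Y_v$ that meets $B(v,r(v)/6)$ has $\ell(C)\le\gamma$.
\end{lemma}
\begin{proof}
Write $a=r(v)$ and $B=B(v,a/3)$. Let $J_x$ be the closed interval with midpoint $\rho(v,x)$ and length $\ell(x)$. Adjacent vertices have intersecting intervals. Choose $s$ uniformly from $[a/6,a/3]$, and let $Y_v=\{x\notin P:s\in J_x\}$.

If $x\in Y_v$, then $x=v$ or the predecessor of $x$ on a shortest path from $v$ lies in $B$. So $x\in N[B]\setminus P$. Also $r(x)\le a+\rho(v,x)\le4a/3+\ell(x)/2$. The probability that $x\in Y_v$ is at most $\min\{1,6\ell(x)/a\}$, so $x$ contributes at most $9\ell(x)$ to the expectation of $r(Y_v)$. By Lemma~\ref{lem:net}, this expectation is at most $9\gamma$.

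If $C$ meets $B(v,a/6)$, then one of its intervals lies entirely below $s$. By connectivity, all of them do. Hence $C$ lies in $B$, and $\ell(C)\le\gamma$.
\end{proof}

For $x\notin P$, let $\omega(x)=\ell(x)/r(x)$. Note that $\omega(x)\le2$. Fix $m\ge2$, and call a walk $T$ in $K'$ \emph{short} if $\omega(T)\le m$.

\begin{lemma}\label{lem:cover}
A short walk can be covered by at most $15m$ balls $B(v,r(v)/6)$ with $v\notin P$.
\end{lemma}
\begin{proof}
Take the first vertex as a center. From a center $v$, follow the walk to the first vertex outside $B(v,r(v)/6)$, and make it the next center. The subwalk $T'$ between these centers, including both, has $\ell(T')>r(v)/6$. Each of its vertices $x$ satisfies $r(x)\le r(v)+\ell(T')\le7\ell(T')$, so $\omega(T')\ge1/7$. Each position of the walk lies in at most two such subwalks. Thus there are at most $14m+1$ centers.
\end{proof}

\subsection{Separating with Short Walks}

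The next two lemmas adapt the argument of~\cite{AST} to the two weights $\omega$ and $r$, whose product is $\ell$.

\begin{lemma}\label{lem:dich}
Let $H$ be a nonempty subgraph of $K'$, and let $A_1,\dots,A_j\subseteq V(H)$ with $j\le h$. We can find either a short walk in $H$ that meets every $A_i$, or a set $Z\subseteq V(H)$ with $r(Z)\le h/m$ such that no component of $H-Z$ meets every $A_i$.
\end{lemma}
\begin{proof}
For $j=0$, take a single vertex as the walk. Otherwise, take $j$ copies of $H$, called layers. For $i<j$ and $v\in A_i$, join the copies of $v$ in layers $i$ and $i+1$. Call the copies of $A_j$ in layer $j$ the targets. Let $D(z)$ be the least $\omega$-weight of a path from layer $1$ to $z$, counting both ends. If some target has $D(z)\le m$, its path projects to the required walk.

Otherwise, choose $s$ uniformly from $(0,m]$, and let $\hat Z=\{z:D(z)-\omega(z)<s\le D(z)\}$. On any path from layer $1$ to a target, the first vertex with $D(z)\ge s$ lies in $\hat Z$. Let $Z$ be the projection of $\hat Z$ to $H$. A component of $H-Z$ that met every $A_i$ would give such a path avoiding $\hat Z$, so there is none. The expectation of $r(Z)$ is at most $j\sum_xr(x)\omega(x)/m\le h/m$.
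\end{proof}

Call $Z\subseteq V(K')$ \emph{cheap} if it is contained in a short walk or satisfies $r(Z)\le h/m$. Subsets of cheap sets are cheap. Call a subgraph $H$ \emph{large} if $\ell(H)>1/2$.

\begin{lemma}\label{lem:ast}
We can find at most $h$ cheap sets whose deletion from $K'$ leaves no large component.
\end{lemma}
\begin{proof}
All neighborhoods are taken in $K'$. We maintain disjoint, connected, pairwise adjacent sets $C_1,\dots,C_j$ and a large component $H$ of $K'-\bigcup_iC_i$ such that each $N(H)\cap C_i$ is cheap. We start with $j=0$. If $K'$ has no large component, there is nothing to prove.

In each step, first discard the sets that are not adjacent to $H$. This preserves the invariant. The remaining sets and $H$ form a $K_{j+1}$-minor, so $j\le h-2$. Apply Lemma~\ref{lem:dich} with $A_i=N(C_i)\cap V(H)$. It returns a cheap set $Z\subseteq V(H)$, which is either the vertex set of a walk or a separating set. If $H-Z$ has no large component, output $Z$ and the sets $N(H)\cap C_i$. This is correct, since nothing disjoint from $H$ is large. Otherwise, let $H'$ be the large component of $H-Z$.

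If $Z$ came from a walk, add $C_{j+1}=Z$ and replace $H$ by $H'$. The invariant is preserved.

In the other case, $H'$ misses some $A_i$. Let $C_i'$ be the vertex set of the component of $K'[C_i\cup(V(H)\setminus V(H'))]$ that contains $C_i$. It includes the nonempty set $A_i$. Let $H''$ be the component of $H-C_i'$ that contains $H'$. Consider an edge $xy$ with $x\in C_i'$ and $y\in V(H'')$. Then $y\in V(H')$, since otherwise $y$ would belong to $C_i'$. As $H'$ misses $A_i$, we have $x\notin C_i$. So $x$ is a neighbor of $H'$ in $H$, which means that $x\in Z$. Hence $N(H'')\cap C_i'$ is cheap, and replacing $C_i,H$ by $C_i',H''$ preserves the invariant.

In both cases $H$ shrinks, so the process ends.
\end{proof}

\begin{lemma}\label{lem:single}
For $0<\beta\le1$, we can find disjoint sets $P,X$ and paths $Q_x$ from each $x\in X$ to $P$ such that $|P|=O(dh^3/\beta^2)$, the graph $K-P-X$ has no large component, and $\sum_{x\in X}\ell(Q_x)\le2\beta$.
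\end{lemma}
\begin{proof}
Take $m=2h^2/\beta$ and $\gamma=\beta/(270hm)$, and apply Lemmas~\ref{lem:net} and~\ref{lem:ast}. Put each cheap set $Z$ with $r(Z)\le h/m$ into $X$. Cover every other cheap set by balls using Lemma~\ref{lem:cover}, and put $Y_v$ into $X$ for each center $v$. Then
\[
r(X)\le h^2/m+h\cdot15m\cdot9\gamma=\beta .
\]
A component of $K'-X$ either avoids all the cheap sets or meets one of these balls. By Lemma~\ref{lem:ast} or Lemma~\ref{lem:fence}, respectively, it is not large. Finally, a $\rho$-shortest path $Q_x$ from $x$ to $P$ has $\ell(Q_x)\le2r(x)$.
\end{proof}

\subsection{Handling All Length Functions}\label{sec:mw}

\begin{proof}[Proof of Theorem~\ref{thm:sep}]
Let $\nu=|V|$, $\beta=\eta/13$ and $T=\lceil\nu^2/\beta\rceil$. Start with $w_1\equiv1$. For $i=1,\dots,T$, apply Lemma~\ref{lem:single} to
\[
\ell_i(v)=\frac3{4\nu}+\frac{w_i(v)}{4w_i(V)},
\]
and add the result to the list. Let $\kappa_i(v)\le\nu$ be the number of its paths that contain $v$, and set $w_{i+1}(v)=w_i(v)(1+\kappa_i(v)/\nu)$. All numbers have polynomial bit length.

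Since $\ell_i\ge3/(4\nu)$, a component that is not large has at most $2\nu/3$ vertices. From $\sum_v\kappa_i(v)\ell_i(v)\le2\beta$ we get $|X|\le8\beta\nu/3\le\eta\nu$ and $w_{i+1}(V)\le(1+8\beta/\nu)w_i(V)$. As $2^z\le1+z$ on $[0,1]$, every vertex satisfies
\[
2^{\sum_i\kappa_i(v)/\nu}\le w_{T+1}(v)\le\nu e^{8\beta T/\nu}.
\]
Hence $\frac1T\sum_i\kappa_i(v)\le9\beta/\ln2\le\eta$. For any $y\ge0$, the average of $\sum_xy(Q_x)=\sum_v\kappa_i(v)y(v)$ over the list is therefore at most $\eta\,y(V)$.
\end{proof}

\section{Dissecting the Graph}\label{sec:diss}

Let $G$ be the input graph of Theorem~\ref{thm:main}, let $R=\lceil\log_{4/3}n\rceil$, and fix $0<\eta\le1/12$.

\subsection{Definition of Dissections}

\begin{definition}[Decomposition]
A \emph{decomposition} of a wired graph is a rooted tree in which every inner node has a left and a right child, together with a partition of the vertices into possibly empty \emph{bags}, one per node. The ends of every edge and wire must lie in bags of \emph{comparable} nodes, meaning nodes on a common path from the root to a leaf. We write $W_t$ for the union of the bags in the subtree of $t$.
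\end{definition}

We transform $G$ into a wired graph with a decomposition. Each unprocessed node holds a vertex set, its \emph{piece}, and the root starts with $V(G)$. A node whose piece $C$ has at most one vertex becomes a leaf with bag $C$. Any other node is processed as follows.
\begin{enumerate}
\item Choose $S\subseteq C$ with $|S|\le8d$.
\item If the graph induced by $C\setminus S$ has a component $K$ with more than $2|C|/3$ vertices, choose a portal separator $(P,X,(Q_x))$ from the list that Theorem~\ref{thm:sep} gives for $K$. Otherwise, let $P=X=\emptyset$. The bag is $S\cup P$.
\item Move the components induced by $C\setminus(S\cup P\cup X)$ into a set $L_1$, largest first, until $|L_1|\ge|C|/3$ or none remain. The others form $L_2$. Both sets have at most $2|C|/3$ vertices.
\item \emph{Split} each $x\in X$ into two copies $x'$ and $x''$. Its edges to $L_2$ go to $x''$. All its other edges, and all its wires, go to $x'$. Add a wire from each of $x'$ and $x''$ to the portal of $x$.
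\item Create two children, with pieces $L_1\cup\{x':x\in X\}$ and $L_2\cup\{x'':x\in X\}$.
\end{enumerate}
Every possible final outcome is a \emph{dissection} of $G$.

By induction, each piece induces a graph isomorphic to a subgraph of $G$, so Theorem~\ref{thm:sep} applies. An edge that leaves a piece ends in the bag of an ancestor, and so does every wire with an end in the piece. Thus the outcome is a decomposition. Its bags have size at most $b=O(dh^3/\eta^2)$.

The piece of a child has at most $(2/3+1/12)|C|=3|C|/4$ vertices, so the depth is at most $R$. The dissection has $\nu\le(13/12)^Rn\le n^2$ vertices and $2(\nu-n)$ wires.

\subsection{Merging the Copies}

\begin{lemma}\label{lem:merge}
Let $\pi$ be an ordering of a dissection of $G$, and let $\bar\pi$ order the vertices of $G$ by their rightmost copies. Then $\cost(\bar\pi)\le\cost(\pi)$. Moreover, the gaps of $\pi$ with load above $8d$ have total load at most $6d\,(\cost(\pi)-|E(G)|)$.
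\end{lemma}
\begin{proof}
Say that a wire \emph{belongs to} $v\in V(G)$ if it was created by splitting a copy of $v$. By induction on the splits, the wires that belong to $v$ connect all copies of $v$ to each other.

For a gap $g\ge1$ of $\bar\pi$, let $\hat g$ be the gap of $\pi$ just after the rightmost copy of the $g$th vertex of $\bar\pi$. Let $v$ be in the front of $g$, with a neighbor $u$ to the left of $g$. All copies of $u$ are to the left of $\hat g$, and the rightmost copy of $v$ is to its right. Some copy $v^*$ of $v$ is adjacent to a copy of $u$. If $v^*$ is to the right of $\hat g$, its link crosses $\hat g$. Otherwise $v$ has copies on both sides, and a wire that belongs to $v$ crosses $\hat g$. Different vertices $v$ give different links. So $\lambda_{\bar\pi}(g)\le\lambda_\pi(\hat g)$, which proves the first claim.

Put $\varphi(\hat g)=\lambda_{\bar\pi}(g)$, and put $\varphi=0$ on the other gaps of $\pi$. Then $\lambda_\pi-\varphi$ is nonnegative and sums to $\cost(\pi)-\cost(\bar\pi)$. At a gap with $\lambda_\pi>8d$, either $\varphi>4d$ or $\lambda_\pi\le2(\lambda_\pi-\varphi)$. These gaps therefore have total load at most $\Lambda(\bar\pi)+2(\cost(\pi)-\cost(\bar\pi))$. Now apply Lemma~\ref{lem:busy} to $\bar\pi$.
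\end{proof}

\subsection{Existence of a Good Dissection}

\begin{theorem}\label{thm:diss}
Let $k=\ic(G)$. Some dissection of $G$ has an ordering of cost at most
\[
|E(G)|+k+6dk\bigl((1+13\eta)^R-1\bigr).
\]
\end{theorem}
\begin{proof}
Start with an optimal ordering of $G$. It has $\Lambda\le6dk$ by Lemma~\ref{lem:busy}. In each round, we process all nodes of one depth and replace the current ordering $\pi$ by an ordering $\pi'$ with
\begin{equation}\label{eq:round}
\Lambda(\pi')-\Lambda(\pi)\le\cost(\pi')-\cost(\pi)\le13\eta\,\Lambda(\pi).
\end{equation}
After $i$ rounds we then have $\Lambda\le6dk(1+13\eta)^i$. Summing the cost increases over the at most $R$ rounds that split vertices gives the theorem.

\paragraph{Choosing $S$.}
Consider a piece $C$ with $|C|\ge2$. Let $u\in C$ have at most $|C|/2$ vertices of $C$ on either side in $\pi$. Let $g_1$ and $g_2$ be the nearest calm gaps to the left and to the right of $u$. Choose $S=C\cap(\Phi(g_1)\cup\Phi(g_2))$, which has size at most $8d$.

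No edge within $C\setminus S$ crosses $g_1$ or $g_2$. So the component $K$, if it exists, lies between these gaps. All gaps strictly between them are busy. Two facts follow for every vertex $v$ of $K$.
\begin{itemize}
\item[(a)] The link of $v$ crosses only busy gaps, because $v\notin\Phi(g_1)$.
\item[(b)] At least one of the two gaps next to $v$ is busy, because $K$ has at least two vertices.
\end{itemize}

\paragraph{Choosing the Separators.}
Let $a(v)$ be the length of the link of $v$, or $0$ if $v$ has none. Let $e(v)$ be the sum of the loads of the two gaps next to $v$. Let $V^*$ be the union of the vertex sets of all components $K$ in this round. By (a), $a(V^*)\le\Lambda(\pi)$. By (b), $e(v)$ is at most twice the load of a busy gap next to $v$, so $e(V^*)\le4\Lambda(\pi)$.

For each $K$, choose the separator that Theorem~\ref{thm:sep} provides for $y=9a+e$. Let $X^*$ be the union of the sets $X$, and let $\kappa(v)$ count the paths $Q_x$ that contain $v$. Then $\kappa\ge1$ on $X^*$, $\kappa=0$ outside $V^*$, and
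\begin{equation}\label{eq:kappa}
\sum_v\kappa(v)\bigl(9a(v)+e(v)\bigr)\le13\eta\,\Lambda(\pi).
\end{equation}

\paragraph{Bounding the Increase.}
Obtain $\pi'$ by replacing every $x\in X^*$ with the consecutive vertices $x',x''$. Consider an old gap $g$. An unsplit vertex is in its new front exactly when it was in $\Phi(g)$. A split vertex has a copy in the new front exactly when it was in $\Phi(g)$. Old wires cross $g$ as before. The two new wires of $x$ cross $g$ only if an edge of $Q_x$ does, and then $Q_x$ meets $\Phi(g)$. So the load of $g$ increases by an amount between $0$ and $3\kappa(\Phi(g))$. The total increase $\Delta$ at old gaps is thus at most $3\sum_v\kappa(v)a(v)$.

No link joins $x'$ to $x''$. Hence every link that crosses the new gap between them also crosses one of the two old gaps next to them. The new gaps therefore have total load at most $e(X^*)+2\Delta$. The cost increases by at most $3\Delta+e(X^*)$, and \eqref{eq:kappa} gives the second inequality of~\eqref{eq:round}.

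By (a), the front of a calm gap avoids $V^*$, so its load does not change. Thus the total load of the calm gaps does not decrease, which is the first inequality of~\eqref{eq:round}.
\end{proof}

\section{Orderings with Few Intervals}\label{sec:few}

This section does not use minor-freeness.

\begin{theorem}\label{thm:few}
Consider a wired graph with $\nu\ge2$ vertices, at most $2\nu$ wires, and a decomposition of depth at most $R$ with bags of size at most $b$. Let $\pi$ be an ordering of minimum cost, and let $0<\delta\le1$. There is an ordering $\pi'$ in which every $W_t$ occupies at most $q=O(bR^2\delta^{-1}\log\nu)$ intervals of positions, and
\[
\cost(\pi')\le\cost(\pi)+\delta\sum_{g:\ \lambda_\pi(g)\ge1/\delta}\lambda_\pi(g).
\]
\end{theorem}
\begin{proof}
Gaps, links and the function $f$ refer to $\pi$. Let $A_t$ be the union of the bags of $t$ and its ancestors, and let $M_t=A_t\cup\{f(v):v\in A_t\}$. The link of $v$ is \emph{owned} by the node of $v$. A wire is owned by the lower of the nodes of its ends. A link owned by $t$ has both ends in $M_t\cap(A_t\cup W_t)$.

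An \emph{$s$-link} is a link owned by a node in the subtree of $s$. Let $c_s(g)\le3\nu$ be the number of $s$-links that cross $g$. If $s$ is a child of $t$, then:
\begin{itemize}
\item[(i)] every $s$-link has both ends in $W_s\cup A_t$;
\item[(ii)] every link with an end in $W_s\setminus M_t$ is an $s$-link.
\end{itemize}
For (ii), note that links owned by $t$ or its ancestors have both ends in $M_t$, while links owned by nodes incomparable with $s$ have no end in $W_s$.

\paragraph{Step 1: Loads Fall and Then Rise.}
A \emph{$t$-segment} is a maximal sequence of consecutive vertices outside $M_t$. Its gaps include the two at its boundary. Fix a $t$-segment and a child $s$ of $t$. Divide the segment into maximal runs inside $W_s$ (\emph{inner runs}) and outside $W_s$ (\emph{outer runs}).

Suppose that we swap two adjacent runs $Y,Y'$, where $Y$ is on the left. Only pairs of an inner and an outer vertex change their order. By (i) and (ii), no link joins such a pair. The function $f$ is also unchanged:
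\begin{itemize}
\item If $v\in W_s$, then $N[v]\subseteq W_s\cup A_t$ contains no outer vertex.
\item If $v\in A_t$, then $f(v)\in M_t$ lies outside the segment.
\item For any other $v$, the set $N[v]$ contains no inner vertex.
\end{itemize}
So the links, and their left and right ends, stay the same.

Let $\Delta(Y)$ be the number of left ends of links in $Y$ minus the number of right ends in $Y$. The swap changes the cost by $\Delta(Y')|Y|-\Delta(Y)|Y'|$, which is nonnegative by optimality. Hence $\Delta(Y)/|Y|$ is nondecreasing along the runs. By (i), $c_s$ is constant across an outer run. By (ii), it changes by $\Delta(Y)$ across an inner run $Y$. Consequently, on the gaps of the segment that are not inside an inner run, $c_s$ is first nonincreasing and then nondecreasing.

\paragraph{Step 2: Rounding.}
A gap is \emph{$t$-admissible} unless it lies between two consecutive vertices that both belong to $W_s\setminus M_t$ for the same child $s$ of $t$. A $t$-admissible gap is also admissible for every descendant of $t$. The \emph{$t$-type} of $g$ is the tuple of values $\lfloor\log_{1+\delta}c_s(g)\rfloor$ over the children $s$ of $t$, where $\log0=-\infty$.

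From the root down, define a set $\Gamma_t$ of gaps. It consists of
\begin{itemize}
\item the gaps $0$ and $\nu$, and all gaps in the set of the parent of $t$;
\item the gaps next to vertices of $M_t$;
\item every two consecutive $t$-admissible gaps that have different $t$-types.
\end{itemize}
All gaps of $\Gamma_t$ are $t$-admissible. We have $|M_t|=O(bR)$, so there are $O(bR)$ $t$-segments. By Step~1, the type changes $O(\delta^{-1}\log\nu)$ times along the admissible gaps of each. Summing over the ancestors gives $|\Gamma_t|\le q$ for a suitable $q=O(bR^2\delta^{-1}\log\nu)$.

The gaps of $\Gamma_t$ divide $\pi$ into \emph{$t$-cells}. The cells of a node refine those of its parent, and each vertex of $M_t$ is a $t$-cell by itself.

\paragraph{Step 3: The New Ordering.}
For a union $J$ of consecutive $t$-cells, we define an ordering $\lst(t,J)$ of $W_t\cap J$. Go through the $t$-cells $I\subseteq J$ from left to right. If $I$ is a single vertex of the bag of $t$, output it. Otherwise, if $t$ has left and right children $s_1$ and $s_2$, output $\lst(s_1,I)$ and then $\lst(s_2,I)$.

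Let $\pi'$ be the list of the root on all vertices. For a child $s$ of $t$ and a $t$-cell $I$, the set $W_s\cap I$ is consecutive in $\pi'$. So $W_s$ occupies at most $q$ intervals.

Let $u\ne v$, and let $t$ be the lowest common ancestor of their nodes. The construction has the following property.
\begin{itemize}
\item[$(*)$] If $u$ and $v$ lie in different $t$-cells, they keep their order. Otherwise they lie below different children of $t$, and the one below the left child comes first.
\end{itemize}
In particular, vertices of comparable nodes keep their order. Moreover, a vertex $z\in M_t\cap(A_t\cup W_t)$ keeps its order relative to every other $u\in A_t\cup W_t$. Indeed, if one of the two is in $A_t$, their nodes are comparable. Otherwise their lowest common ancestor lies in the subtree of $t$, where $z$ is a cell by itself.

Applying this to the node $t$ of $v$ and $z=f(v)$ shows that $f(v)$ is still leftmost in $N[v]$. Thus $\pi$ and $\pi'$ have the same links.

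\paragraph{Step 4: The Cost.}
A link \emph{passes over} $u$ if $u$ lies strictly between its ends. Let $\ov(u)$ and $\ov'(u)$ count these links in $\pi$ and $\pi'$. Then
\[
\cost(\pi')-\cost(\pi)=\sum_u\bigl(\ov'(u)-\ov(u)\bigr).
\]
We claim that $\ov'(u)\le(1+\delta)\ov(u)$. By Step~3, a link whose owner is comparable with the node of $u$ passes over $u$ in both orderings or in neither. Every other link is an $s$-link for exactly one node $s$ whose sibling $s'$ has $u\in W_{s'}$. Fix such siblings, let $t$ be their parent, and let $I$ be the $t$-cell of $u$. We assume that $s'$ is the left child. The other case follows by exchanging left and right.

Let $g_0$ be the left boundary of $I$. By (i) and $(*)$, an end of an $s$-link precedes $u$ in $\pi'$ exactly when it lies to the left of $g_0$ in $\pi$. So $c_s(g_0)$ of the $s$-links pass over $u$ in $\pi'$.

Let $g$ be the left boundary of the maximal run of $W_{s'}\cap I$ in $\pi$ that contains $u$. No $s$-link has an end in this run, so $c_s(g)$ of them pass over $u$ in $\pi$. Both $g_0$ and $g$ are $t$-admissible, and no gap in $(g_0,g]$ belongs to $\Gamma_t$. Hence they have the same $t$-type, and $c_s(g_0)\le(1+\delta)c_s(g)$. This proves the claim.

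Both counts are integers, so $\ov'(u)\le\ov(u)$ whenever $\ov(u)<1/\delta$. Since $\ov(u)\le\lambda_\pi(\pi(u))$, summing over $u$ proves the theorem.
\end{proof}

\section{Final Algorithm}\label{sec:final}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $k=\ic(G)$. We may assume that $h\le n+1$. We may also assume that $\eps\ge n^{-2}$, since $k<n^2$ and this accuracy already forces an optimal answer. Set
\[
\eta=\frac{\eps}{312\,dR},\qquad\delta=\frac{\eps}{24\,d}.
\]
Let $b$ be as in Section~\ref{sec:diss}, and let $q$ be the bound of Theorem~\ref{thm:few} for $n^2$ vertices. Call an ordering of a dissection \emph{simple} if every $W_t$ occupies at most $q$ intervals.

\paragraph{Approximation Guarantee.}
We have $(1+13\eta)^R-1\le26\eta R=\eps/(12d)$. By Theorem~\ref{thm:diss}, some dissection has a minimum-cost ordering $\pi$ with
\[
\cost(\pi)-|E(G)|\le(1+\eps/2)k\le2k .
\]
Since $1/\delta>8d$, Lemma~\ref{lem:merge} shows that the gaps of load at least $1/\delta$ have total load at most $12dk$. Theorem~\ref{thm:few} now gives a simple ordering of cost at most
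\[
\cost(\pi)+12d\delta k\le|E(G)|+(1+\eps)k .
\]
It therefore suffices to find a cheapest simple ordering over all dissections. Lemmas~\ref{lem:merge} and~\ref{lem:profile} turn it into the required supergraph.

\paragraph{The Recursion.}
We try every value $\nu\le n^2$ for the number of vertices of the dissection. Each vertex $v$ will receive a position $\pi(v)\in[\nu]$ and a start $\sigma(v)\in[\nu]$, subject to
\begin{equation}\label{eq:start}
\sigma(v)\le\pi(u)\qquad\text{for all }u\in N[v].
\end{equation}
For a fixed ordering $\pi$, the minimum over $\sigma$ of $\sum_v(\pi(v)-\sigma(v))$, plus the total length of the wires, equals $\cost(\pi)$.

A call for a node $t$ receives its piece with all incident edges and wires, the positions and starts of the vertices in the bags of its proper ancestors, and a set $U\subseteq[\nu]$ to be occupied by $W_t$. The root receives $U=[\nu]$. The call tries all combinations of the following choices.
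\begin{enumerate}
\item A way to process $t$, as in Section~\ref{sec:diss}.
\item Distinct positions in $U$, and starts, for the vertices of the bag. They must satisfy every constraint~\eqref{eq:start} whose vertices have now been placed.
\item For an inner node, a partition of the remaining positions of $U$ into one set for each child, each a union of at most $q$ intervals. For a leaf, no position may remain.
\end{enumerate}
The value of a combination is the sum of $\pi(v)-\sigma(v)$ over the bag, the lengths of the wires owned by $t$, and the values of the calls for the children. The call returns the least value with a witness, or $\infty$ if there is no valid combination.

No edge or wire joins the pieces of the two children, and their sets of positions are disjoint. So the two calls are independent. Every constraint is checked, and every wire is paid for, at the lower of the nodes of its ends. Hence the root calls minimize the cost over exactly the simple orderings of all dissections.

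\paragraph{Running Time.}
A call tries $n^{O(d+b+q)}=n^{O(q)}$ combinations, and the recursion has at most $R+1$ levels. It therefore takes time $n^{O(qR)}$ and polynomial space. Finally, $b=O(d^3h^3\eps^{-2}\log^2n)$, so
\[
qR=O(d^4h^3\eps^{-3}\log^6n)=O(h^8\eps^{-3}\log^6n).\qedhere
\]
\end{proof}

\end{document}
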